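# Greedy learning at the entropy rate: a sharp log log m oracle inequality for arbitrary dictionaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We strengthen the oracle inequality of Barron, Cohen, Dahmen and DeVore for greedy regression. For any dictionary of $m$ functions, bounded or not, a polynomial-time greedy estimator satisfies an oracle inequality with leading constant 1. Its remainder is controlled by a single entropy number of the convex hull of the dictionary, up to a factor $\log\log m$, and no estimator can avoid this factor. In Gaussian regression with an arbitrary fixed design, a sparse greedy estimator is within $O((\log\log m)^{3/2})$ of the minimax risk over the $\ell_1$ ball. The previous polynomial-time guarantee was $O(\log m)$. The proofs also determine the sharp order in the Milman–Szarek "geometric lemma" and disprove its conjectured form.

## 1. Background and results

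Throughout, $C,c>0$ are absolute constants that may change from line to line. We write $|\cdot|$ for the Euclidean norm, $\mathbb B$ for its unit ball, and $\operatorname{aco}A=\operatorname{conv}(\pm A)$. The entropy number $\varepsilon_k(K)$ is the least radius for which $2^k$ balls cover $K$. The width of a set $S$ is
$$w(S)=E\sup_{u\in S}\langle\xi,u\rangle,$$
where $\xi$ is either a standard Gaussian vector or a vector of independent uniform signs. Running times count real arithmetic operations.

We observe $n\ge16$ independent copies of $(x,y)\sim\rho$, with $|y|\le B$. Let $f_\rho(x)=E(y\mid x)$, let $\|\cdot\|$ be the norm of $L_2(\rho_X)$, and let $T$ be truncation to $[-B,B]$.

### 1.1 Previous results

The main theorem of Barron, Cohen, Dahmen and DeVore [1, Theorem 3.1] concerns a dictionary $\mathcal D$ of $m\le n^a$ functions. It gives a greedy estimator such that, for all $k\ge1$ and $h\in\operatorname{span}\mathcal D$,
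$$E\|\hat f-f_\rho\|^2\le 2\|h-f_\rho\|^2+\frac{8\|h\|_{\mathcal L_1}^2}{k}+C_{a,B}\frac{k\log n}{n}.\tag{1}$$
This bound does not use the geometry of $K=\operatorname{aco}\mathcal D$.

Without noise, Siegel and Xu [2] and Li and Siegel [3] showed that $k$ orthogonal greedy steps approximate every element of $K$ with error $O(\varepsilon_k(K))$. The corresponding statistical benchmark is the entropy rate $\min_k(\varepsilon_k(K)^2+k/n)$ of Yang and Barron [4]. With noise, the best general results I know are the following.

* Bounds based on Maurey's sampling argument depend on the size of the dictionary [5, 6]. Bounds based on chaining involve the entropy at many scales [7, 8].
* For an arbitrary fixed design with Gaussian noise, Zhang [9] gave an estimator within $O(\sqrt{\log m})$ of the minimax risk over $K$, and a polynomial-time estimator within $O(\log m)$. Neykov's recent efficient estimators [10] concern type-2 bodies and symmetric norm balls, and do not cover general $K$.
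* If $K$ is the convex hull of $2^k$ points and is covered by $2^k$ unit balls, Milman and Szarek [11] proved the Gaussian width bound $w(K\cap\mathbb B)\le C\sqrt k\log^3k$. Their "geometric lemma" conjecture, as stated in [12, Section 5], is that $C\sqrt k$ suffices.

### 1.2 New results

Let $\mathcal D\subset L_2(\rho_X)$ be a countable dictionary with at most $m$ distinct restrictions to any $n$ points. Any dictionary of size $m$ qualifies. Put $N=\lfloor n/2\rfloor+1$. For $\mathbf x=(x_1,\dots,x_N)$ let $\|g\|_N^2=N^{-1}\sum_i g(x_i)^2$. Fix one of two normalizations:

* **(E)** $\omega_g=\|g\|_N$ and $\bar\omega_g=\|g\|$. This is the normalization of [1] and requires no boundedness.
* **(U)** $\omega_g=\bar\omega_g=1$, when $\sup|g|\le1$ for all $g\in\mathcal D$.

Let $\|h\|_{\mathcal L_1}$ be the infimum of $\sum|c_g|\bar\omega_g$ over finite expansions $h=\sum c_gg$. With $0/0=0$, set
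$$a_g=\frac{(g(x_1),\dots,g(x_N))}{\sqrt N\,\omega_g}\in\mathbb B,\qquad K_{\mathbf x}=\operatorname{aco}\{a_g:g\in\mathcal D\}.$$
For an integer $k\ge\log(2m)$, define
$$\ell=\log(e+m/k),\qquad L=\log(e\ell)\le C\log\log(16m),$$
$$\delta_k(K)=\min\Big\{L\,\varepsilon_k(K),\ \sqrt{\ell/k},\ \sum_{j\ge0}2^{j/2}\varepsilon_{2^jk}(K)\Big\}.\tag{2}$$
The last two entries of (2) are the classical sampling and chaining bounds. The first entry is new.

**Theorem 1 (oracle inequality).** The randomized greedy estimator $\hat f$ of Section 4 uses only $B$, the dictionary and the data. Given the vectors $a_g$, it can be evaluated at any point in time polynomial in $n$ and $m$. For every $h\in\operatorname{span}\mathcal D$,
$$E\|\hat f-f_\rho\|^2\le\|h-f_\rho\|^2+CB\|h\|_{\mathcal L_1}\,\delta\sqrt{\frac kn}+CB^2\,\frac{k+\log\log n}{n}\tag{3}$$
whenever $(k,\delta)$ satisfies either of the following conditions.

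(a) $\log(2m)\le k\le n$, $\delta\ge1/n$, and $\Pr\{\delta_k(K_{\mathbf x})>\delta\}\le k/n$ for $\mathbf x\sim\rho_X^N$.

(b) The normalization is (U), $\#\mathcal D\le m$, $\log(2mn)\le k\le n$, and
$$\delta=\log\log(16mn)\,\big(\varepsilon_k(\operatorname{aco}\mathcal D)+\sqrt{k/n}\big),$$
where the entropy number is taken in $L_2(\rho_X)$.

Theorem 1 contains (1), with both constants 2 and 8 replaced by 1. To see this, apply (a) with index $\lceil\log 2m\rceil$ and the second entry of (2). (If that index exceeds $n$, the claim is trivial.) When $m\le n^a$, the middle term of (3) is at most
$$C_aB\|h\|_{\mathcal L_1}\sqrt{\frac{\log n}n}\le\frac{\|h\|^2_{\mathcal L_1}}k+C_a'B^2\frac{k\log n}n\qquad\text{for every }k\ge1.$$

Theorem 1 also improves exponents. Consider Heaviside units on $\mathbb R^d$, $d\ge2$, with rational parameters and normalization (U). Here $m=O(n^d)$, and the dictionary has empirical covering numbers $O(\epsilon^{-2d})$ by the packing lemma [13, Section 5.3]. The Ball–Pajor theorem [14] then gives $\varepsilon_j(K_{\mathbf x})\le C_dj^{-\alpha}$ with $\alpha=\frac12+\frac1{2d}$, so $\delta_k\le C_d'k^{-\alpha}$.

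If $f_\rho\in[L_2(\rho_X),\mathcal L_1]_{\vartheta,\infty}$, then $\inf_h(\|h-f_\rho\|^2+\delta^2\|h\|_{\mathcal L_1}^2)=O(\delta^{2\vartheta})$. Choosing $k\asymp n^{1/(1+2\alpha\vartheta)}$ in (3) gives the rate
$$n^{-(d+1)\vartheta/(d+(d+1)\vartheta)},$$
where [1] gives $(n/\log n)^{-\vartheta/(1+\vartheta)}$.

The doubly logarithmic factor in Theorem 1(a) is necessary.

**Theorem 2 (optimality).** For every large $n$ there are a design distribution, a dictionary of size $m\le n$ with normalization (E), and an integer $k\asymp\sqrt n$ with the following properties. With probability at least $1-1/n$ we have $\varepsilon_k(K_{\mathbf x})\le C/\sqrt k$. Yet for every estimator there are a law $\rho$ with this design and $|y|\le1$, and a function $h$ with $\|h\|_{\mathcal L_1}\le2$, such that
$$E\|\hat f-f_\rho\|^2\ge\|h-f_\rho\|^2+c\,\frac{\log\log n}{\sqrt n}.$$

This matches (3). Hence $L$ cannot be replaced by $o(\log\log m)$, whatever the running time.

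**Theorem 3 (every fixed design).** Let $A\subset\mathbb R^N$ be any set of $m$ vectors and let $K=\operatorname{aco}A$. Observe $Y\sim\mathcal N(\theta,\sigma^2I)$, with $\theta\in K$ and $\sigma$ known. Let
$$\mathcal R^*=\inf_{\tilde\theta}\sup_{\theta\in K}E|\tilde\theta-\theta|^2.$$
A randomized polynomial-time greedy estimator returns a linear combination $\hat\theta$ of $\hat s$ elements of $A$ such that
$$\sup_{\theta\in K}E\big(|\hat\theta-\theta|^2+\sigma^2\hat s\big)\le C\,(\log\log 16m)^{3/2}\,\mathcal R^*.$$

This improves both of Zhang's factors. The upper bounds rest on the following geometric theorem.

**Theorem 4 (width and entropy).**

(a) Let $K=\operatorname{aco}A\subset\mathbb R^N$ with $\#A\le m$, and let $k\ge\log(2m)$. For every $r>0$,
$$w(K\cap r\mathbb B)\le C\sqrt k\,\big(r+L\,\varepsilon_k(K)\big).$$
If $A\subset\mathbb B$, then $L\varepsilon_k(K)$ may be replaced by $\delta_k(K)$.

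(b) Consider all convex hulls $K$ of at most $2^k$ points, in any dimension, that are covered by $2^k$ unit balls. For large $k$, the supremum of the Gaussian width $w(K\cap\mathbb B)$ over these sets has order $\sqrt k\log k$. In particular, the geometric lemma conjecture in [12] is false.

**Limitations.** The estimator of Theorem 1 is more expensive than that of [1]. It reruns the greedy algorithm at each query point, so it is not one fixed sparse expansion. I do not know whether the factor in Theorem 3 can be made constant in polynomial time.

## 2. The width bound

We use two standard facts.

* If $U\subset\mathbb B$ is finite, then $w(U)\le\sqrt{2\log\#U}$.
* *Maurey's argument.* Each $\theta\in\operatorname{aco}A$ is the mean of a random element of $\pm A$. The average $X_0$ of $s$ independent copies satisfies $EX_0=\theta$. For any orthogonal projection $P$, it also satisfies $E|P(X_0-\theta)|^2\le\max_{a\in A}|Pa|^2/s$.

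We first reduce the radius of $A$ by removing a subspace. Such reductions appear in [3, 9], and the exchange procedure below is that of [15].

**Lemma 5.** Given a finite set $A$ and $k\ge1$, one can compute in polynomial time a subspace $V$, spanned by fewer than $2k$ elements of $A$, with the following property. Put $R=\max_{a\in A}\operatorname{dist}(a,V)$. Either $R=0$, or the absolutely convex hull of some $2k$ elements of $A$ contains a centered $k$-dimensional ball of radius $R/(4\sqrt k)$.

In particular, if every such hull is covered by $2^k$ balls of radius $\epsilon$, then $R\le8\sqrt k\,\epsilon$.

*Proof.* If $A$ has rank less than $2k$, take $V=\operatorname{span}A$. Otherwise, select $2k$ elements by Gram–Schmidt, always taking the largest residual. Then exchange a selected element for another element of $A$ as long as this more than doubles the volume of the selected parallelepiped.

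There are $O(k\log 2k)$ exchanges. Indeed, let $d_1\ge\dots\ge d_{2k}$ be the Gram–Schmidt residual lengths. Then $A$ lies in $\sqrt{2k}$ times an ellipsoid with semiaxes $d_1,\dots,d_{2k},d_{2k},\dots$. So no volume exceeds $(2k)^k$ times the initial volume $\prod d_i$.

Let $G$ be the matrix of the final columns. Choose the column whose distance $d$ to the span of the others is smallest, and let $V$ be that span. The stopping rule gives $R\le2d$.

The diagonal entries of $(G^\top G)^{-1}$ are the inverse squared distances of each column to the span of the others. Hence $\operatorname{tr}(G^\top G)^{-1}\le2k/d^2$, and the $k$ largest singular values of $G$ are at least $d/\sqrt2$. The absolutely convex hull of the columns contains $G\mathbb B/\sqrt{2k}$. It therefore contains a centered $k$-dimensional ball of radius $d/(2\sqrt k)\ge R/(4\sqrt k)$.

The last assertion follows by comparing $k$-dimensional volumes. ∎

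Now let $\#A\le m$, $K=\operatorname{aco}A$, $k\ge\log(2m)$ and $s=\lceil k/\ell\rceil$. Since $\ell\le2k$, we have $s\le3k/\ell$. The set $A_s$ of averages of $s$ elements of $\pm A$, with repetition allowed, satisfies
$$\log\#A_s\le\log\binom{2m+s}{s}\le s\log\big(e(1+2\ell m/k)\big)\le4s\ell\le12k.\tag{4}$$

The next proposition is the key step. We repeatedly average two independent copies of a random vector and round the result to a net. Averaging reduces the variance geometrically, and rounding keeps the number of possible values fixed.

**Proposition 6.** Let $\mathcal S\supset A_s$ be finite, with $\log\#\mathcal S\le13k$. Let $\epsilon>0$, and suppose that a map $q:\mathcal S^2\to\mathcal S$ satisfies $|q(a,b)-(a+b)/2|\le\epsilon$ for all $a,b$. Suppose also that $A$ lies within distance $R$ of a subspace $V$ with $\dim V\le2k$. Then
$$w(K\cap r\mathbb B)\le C\sqrt k\Big(r+\epsilon\log\Big(e+\frac R{\epsilon\sqrt s}\Big)\Big).$$

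*Proof.* Let $P$ be the projection onto $V^\perp$. Let $U$ consist of $0$ and the normalizations of all nonzero vectors of the forms
$$Pa,\qquad P\big(\tfrac{a+b}2-q(a,b)\big),\qquad a,b\in\mathcal S.$$
Then $Z=\max_{u\in U}\langle\xi,u\rangle$ is nonnegative, and $EZ\le C\sqrt k$.

Fix $\xi$ and $\theta\in K\cap r\mathbb B$. Let $X_0\in A_s$ be Maurey's random average, with mean $\theta$. Given $X_j$, take an independent copy $X_j'$ and put
$$X_{j+1}=q(X_j,X_j'),\qquad D_j=\tfrac12(X_j+X_j')-X_{j+1}.$$
Then $|D_j|\le\epsilon$ and, for every $J$,
$$\theta=EX_J+\sum_{j<J}ED_j.\tag{5}$$

Let $v_j=(E|P(X_j-EX_j)|^2)^{1/2}$. We have $v_0\le R/\sqrt s$. Independence and the triangle inequality in $L_2$ give $v_{j+1}\le v_j/\sqrt2+\epsilon$. Thus $v_J\le2^{-J/2}v_0+4\epsilon$.

Take $J=\lceil2\log_2(e+R/(\epsilon\sqrt s))\rceil$, so that $v_J\le5\epsilon$. By (5), $|EX_J|\le r+J\epsilon$. Hence $E|PX_J|\le r+(J+5)\epsilon$.

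Every value of $PX_J$ or $PD_j$ equals its length times an element of $U$. Applying (5) again,
$$\langle\xi,P\theta\rangle\le Z\Big(E|PX_J|+\sum_{j<J}E|PD_j|\Big)\le Z\big(r+(2J+5)\epsilon\big).$$
Also $\langle\xi,(I-P)\theta\rangle\le r|(I-P)\xi|$, and $E|(I-P)\xi|\le\sqrt{2k}$. Take the supremum over $\theta$, then the expectation over $\xi$. ∎

**Proof of Theorem 4(a).** We may assume $\varepsilon_k(K)>0$. Let $\mathcal S$ be the union of $A_s$ and a $2\varepsilon_k(K)$-net of $K$ consisting of at most $2^k$ points of $K$. Since $K$ is convex, a map $q$ exists with $\epsilon=2\varepsilon_k(K)$. Lemma 5 gives a subspace with $R\le4\sqrt k\,\epsilon$, so $R/(\epsilon\sqrt s)\le4\sqrt\ell$. Proposition 6 proves the first assertion.

For the second entry of (2), suppose $A\subset\mathbb B$ and argue as in [6]. Here $E|X_0|\le r+s^{-1/2}$. Normalizing the elements of $A_s$ and using (4) gives $w(K\cap r\mathbb B)\le C\sqrt k(r+\sqrt{\ell/k})$.

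For the third entry, let $\pi_j\theta$ be a nearest center in an optimal cover of $K$ by $2^{2^jk}$ balls. Write $\theta=\pi_0\theta+\sum_{j\ge0}(\pi_{j+1}\theta-\pi_j\theta)$. The first term has length at most $r+\varepsilon_k$ and takes at most $2^k$ values. The $j$th increment has length at most $2\varepsilon_{2^jk}$ and takes at most $2^{3\cdot2^jk}$ values. Summing the bounds for finite sets finishes the proof. ∎

**Upper bound in Theorem 4(b).** Let $K=\operatorname{conv}S$ and $x_0\in K\cap\mathbb B$. Then $(K\cap\mathbb B)-x_0\subset(K-K)\cap2\mathbb B$. Moreover $K-K=\operatorname{aco}(S-S)$ and $\varepsilon_{2k}(K-K)\le2$. Apply (a) with $m=4^k$ and index $2k$. The lower bound is proved in Section 6. ∎

## 3. Noise and greedy iterations

Let $\|\cdot\|_K$ be the norm on $\operatorname{span}K$ whose unit ball is $K=\operatorname{aco}A$. Set it equal to $+\infty$ outside this span. For $\lambda>0$ define
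$$\Delta_\lambda(\xi)=\sup_{|u|\le1}\big(\langle\xi,u\rangle-\lambda\|u\|_K\big)\in[0,|\xi|].$$
By homogeneity,
$$\langle\xi,u\rangle\le\lambda\|u\|_K+\Delta_\lambda|u|\qquad\text{for all }u.\tag{6}$$

**Lemma 7.** If $w(K\cap\delta\mathbb B)\le\gamma\delta$ with $\gamma\ge1$, then $E\Delta_\lambda^2\le C\gamma^2$ for all $\lambda\ge4\gamma\delta$.

*Proof.* By Markov's inequality, $\sup_{u\in K\cap\delta\mathbb B}\langle\xi,u\rangle\le4\gamma\delta$ with probability at least $1/2$. On this event, $\langle\xi,u\rangle\le4\gamma\delta(\|u\|_K+|u|/\delta)$ for all $u$, so $\Delta_\lambda\le4\gamma$.

The function $\Delta_\lambda$ is convex and 1-Lipschitz. Its variance is therefore at most 4, by the Gaussian or the convex Poincaré inequality [16, Chapter 3]. Chebyshev's inequality gives $E\Delta_\lambda\le4\gamma+3$, and the claim follows. ∎

The relaxed greedy iteration with target $z$ starts from $u_0=0$. At step $t\ge1$ it sets
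$$\begin{gathered}\eta_t=\tfrac2{t+1},\qquad r_t=z-(1-\eta_t)u_{t-1},\\ b_t\in\arg\max_{b\in\pm A}\langle r_t,b\rangle,\qquad u_t=(1-\eta_t)u_{t-1}+\beta_tb_t.\end{gathered}\tag{7}$$
For $\tau>0$, let $p(z)$ minimize $F_z(u)=|z-u|^2+2\tau\|u\|_K$. Strong convexity gives
$$F_z(u)\ge F_z(p(z))+|u-p(z)|^2.\tag{8}$$
The following lemma is essentially known [1, 5].

**Lemma 8.**

(i) If $A\subset\mathbb B$ and $\beta_t=(\langle r_t,b_t\rangle-\tau)_+$, then $|u_t-p(z)|^2\le4\|p(z)\|_K^2/(t+1)$.

(ii) If $A\subset R\mathbb B$ and $\beta_t=\eta_t$, then $u_t\in K$, and $|z-u_t|^2\le|z-u|^2+4R^2/(t+1)$ for all $u\in K$.

*Proof.* For every $u$, convexity gives
$$|r_t|^2-2\eta_t\langle r_t,u\rangle\le|r_t-\eta_tu|^2\le(1-\eta_t)|z-u_{t-1}|^2+\eta_t|z-u|^2.\tag{9}$$

For (i), put $p=p(z)$ and $M=\|p\|_K$. We have
$$F_z(u_t)\le|r_t|^2+2\tau(1-\eta_t)\|u_{t-1}\|_K+\big[\beta_t^2-2\beta_t\langle r_t,b_t\rangle+2\tau\beta_t\big].$$
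The chosen $\beta_t$ minimizes the bracket over $[0,\infty)$, so we may replace it by $\eta_tM$. Now use $M\langle r_t,b_t\rangle\ge\langle r_t,p\rangle$ and (9). For $e_t=F_z(u_t)-F_z(p)$ we obtain
$$e_t\le(1-\eta_t)e_{t-1}+\eta_t^2M^2.$$
Since $\eta_1=1$, induction gives $e_t\le4M^2/(t+1)$. Then (8) proves (i).

For (ii), use $\langle r_t,b_t\rangle\ge\langle r_t,u\rangle$ and (9). They give the same recursion for $e_t=|z-u_t|^2-|z-u|^2$, with $R$ in place of $M$. ∎

## 4. Random design: proof of Theorem 1

### 4.1 The estimator

Draw independent uniform signs $\xi_1,\dots,\xi_{N-1}$. For each $\lambda$ in the grid $\{2^j:|j|\le\lceil\log_2n\rceil\}$, define $f_\lambda(x)$ as follows.

1. Form the vectors $a_g$ on the design $(x_1,\dots,x_{N-1},x)$.
2. Set $z=(y_1+B\xi_1,\dots,y_{N-1}+B\xi_{N-1},0)$.
3. Run $16n^6$ steps of (7), with the coefficients of Lemma 8(i) and $\tau=3B\lambda$.
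4. Return the last coordinate, truncated to $[-B,B]$.

Combine the functions $f_\lambda$ by the progressive mixture rule, using the remaining $n'=\lceil n/2\rceil$ observations $(x'_l,y'_l)$. That is, for $0\le i\le n'$, form the mixture with weights proportional to
$$\exp\Big(-\frac1{8B^2}\sum_{l\le i}(y'_l-f_\lambda(x'_l))^2\Big),$$
and let $\hat f$ be the average of these mixtures. For $J$ fixed candidates bounded by $B$, the expected squared risk of this rule exceeds that of the best candidate by at most $8B^2\log J/(n'+1)$; see [17]. Hence
$$E\|\hat f-f_\rho\|^2\le\min_\lambda E\|f_\lambda-f_\rho\|^2+CB^2\frac{\log\log n}n.\tag{10}$$

### 4.2 A leave-one-out inequality

Appending the query point and using a leave-one-out bound follows Forster and Warmuth's method for linear regression [18]. Random label corruption appears in a leave-one-out analysis for classification in [19]. Here the two perturbed labels $y_i\pm B$ lie on opposite sides of the placeholder $0$, which lets us use monotonicity.

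**Lemma 9.** Fix $K$ and $y\in[-B,B]^N$, and let $\tau=3B\lambda$. Put $z=y+B\xi$, where $\xi$ is a uniform sign vector. Let $z^{(i)}$ be $z$ with coordinate $i$ replaced by $0$, and put $q_i=p(z^{(i)})_i$. For every $h\in\operatorname{span}K$,
$$E\sum_{i=1}^N(y_i-Tq_i)^2\le|y-h|^2+12B\lambda\|h\|_K+9B^2E\Delta_\lambda^2.$$

*Proof.* Adding (8) for two targets $z,z'$ gives $\langle z-z',p(z)-p(z')\rangle\ge0$. So $p(z)_i$ is nondecreasing in $z_i$.

Write $p=p(z)$. Fix all signs except $\xi_i$, and let $p_i^\pm$ be the two possible values of $p_i$. Since $y_i-B\le0\le y_i+B$, we have $p_i^-\le q_i\le p_i^+$. Therefore
$$E_{\xi_i}|q_i-p_i|=\tfrac12(p_i^+-p_i^-)=E_{\xi_i}(\xi_ip_i).$$
Also
$$(y_i-Tq_i)^2\le(y_i-Tp_i)^2+4B|q_i-p_i|\le(y_i-p_i)^2+4B|q_i-p_i|.$$
Summing over $i$ and using $E\langle\xi,h\rangle=0$ gives
$$E\sum_i(y_i-Tq_i)^2\le E\big[|y-p|^2+4B\langle\xi,p-h\rangle\big].$$
By (8) with $u=h$,
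$$|y-p|^2\le|y-h|^2+2B\langle\xi,p-h\rangle-|p-h|^2+6B\lambda(\|h\|_K-\|p\|_K).$$
By (6),
$$6B\langle\xi,p-h\rangle-|p-h|^2\le6B\lambda(\|p\|_K+\|h\|_K)+9B^2\Delta_\lambda^2.$$
The last three displays prove the lemma. ∎

### 4.3 Proof of part (a)

In Step 3 of the estimator, $F_z(p)\le F_z(0)\le4B^2N$ and $\lambda\ge1/(2n)$. Thus $\|p\|_{K_{\mathbf x}}\le2Bn^2$. By Lemma 8(i), the computed vector is within $B/n$ of $p$. Replacing it by $p$ changes the risk by at most $4B^2/n$.

Let $(x_N,y_N)$ now denote an independent test observation, and let $\xi_N$ be a further sign. The triples $(x_i,y_i,\xi_i)$ are exchangeable. Both $K_{\mathbf x}$ and $p$ are equivariant under permutations of the coordinates. Hence
$$E(y_N-Tq_N)^2=\frac1NE\sum_i(y_i-Tq_i)^2.$$

If $h=\sum c_gg$, the vector $(h(x_i))_i$ has $K_{\mathbf x}$-norm at most $\sqrt N\sum|c_g|\omega_g$. In both normalizations, $E\omega_g\le\bar\omega_g$. Apply Lemma 9 conditionally on the sample, take expectations, and subtract the risk of $f_\rho$. This gives
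$$E\|f_\lambda-f_\rho\|^2\le\|h-f_\rho\|^2+\frac{12B\lambda}{\sqrt N}\|h\|_{\mathcal L_1}+\frac{9B^2}NE\Delta_\lambda^2+\frac{4B^2}n.\tag{11}$$

By Theorem 4(a), there is an absolute constant $C_1\ge1$ such that
$$\Pr\big\{w(K_{\mathbf x}\cap\delta\mathbb B)>C_1\sqrt k\,\delta\big\}\le k/n.\tag{12}$$
Put $\lambda_0=4C_1\sqrt k\,\delta\ge1/n$. Let $\lambda$ be the smallest grid value that is at least $\min(\lambda_0,n)$. Then $\lambda\le2\lambda_0$.

If $\lambda\ge n$, then $\Delta_\lambda=0$, because $K_{\mathbf x}\subset\mathbb B$ and $|\xi|=\sqrt N$. Otherwise $\lambda\ge\lambda_0$. In that case Lemma 7, (12) and the bound $\Delta_\lambda^2\le N$ give $E\Delta_\lambda^2\le Ck$. Substituting into (11) and (10) proves (3). ∎

### 4.4 Proof of part (b)

It suffices to prove (12) for the stated $\delta$. Put $\epsilon=\varepsilon_k(\operatorname{aco}\mathcal D)+\sqrt{k/n}$. Choose a $2\epsilon$-net $\mathcal M\subset\operatorname{aco}\mathcal D$ in $L_2(\rho_X)$ with at most $2^k$ elements, and let $\pi$ be a nearest-point map onto it. Let $\mathcal S$ be the union of $\mathcal M$ and all averages of $s=\lceil k/\ell\rceil$ elements of $\pm\mathcal D$.

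For a fixed function $v$ with $\sup|v|\le2$, the exponential Markov inequality and the bound $e^t\le1+2t$ on $[0,1]$ give
$$\Pr\{\|v\|_N^2>2\|v\|^2+4t/N\}\le e^{-t}\qquad(t>0).$$
We apply this, with a union bound, to $v=u-\pi u$ for two families of functions $u$.

* The midpoints of pairs in $\mathcal S$. By (4), there are at most $e^{Ck}$ of them.
* The combinations of at most $2k$ dictionary elements whose coefficients lie in $(2kn)^{-1}\mathbb Z$ and have $\ell_1$ norm at most 1. There are at most $e^{Ck\log(2mn)}$ of them.

With probability at least $1-1/n$, we obtain $\|u-\pi u\|_N\le C\epsilon$ on the first family and $\|u-\pi u\|_N\le C\epsilon\sqrt{\log(2mn)}$ on the second.

On this event, the sample vectors of the functions in $\mathcal S$ satisfy the midpoint hypothesis of Proposition 6 with error $C\epsilon$. Rounding coefficients toward zero shows that every absolutely convex combination of $2k$ dictionary elements is uniformly within $1/n$ of the second family. So the hull of any $2k$ vectors $a_g$ is covered by $2^k$ balls of radius $C\epsilon\sqrt{\log(2mn)}$.

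Lemma 5 now gives $R\le C\epsilon\sqrt{k\log(2mn)}$. Hence $R/(\epsilon\sqrt s)\le C\log(2mn)$, and Proposition 6 yields (12). ∎

## 5. Fixed design: proof of Theorem 3

Rescale so that $\sigma^2=1/2$, and put $\Lambda=\log\log(16m)$. Testing between two opposite points of $K$ gives $\mathcal R^*\ge c\min(1,\max_{a\in A}|a|^2)$. If $A\subset\mathbb B$, we return $0$. We may therefore assume $\mathcal R^*\ge c$.

**The estimator.** Add and subtract an independent $\mathcal N(0,I/2)$ vector. This gives independent observations $Y^\pm=\theta+\xi^\pm$ with standard Gaussian noise. Let $k_{\max}$ be the first power of two that is at least $N$. For each $k=1,2,4,\dots,k_{\max}$:

1. Compute $V$ from Lemma 5. Let $P$ be the projection onto $V^\perp$, and let $Q=I-P$.
2. Select a maximal subset $A'\subset PA$ with pairwise distances greater than $2\sqrt k$.
3. Run $k$ steps of (7) on $A'$, with target $PY^+$ and $\beta_t=\eta_t$. Set $\hat\theta_k=QY^++u_k$.

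Return $\hat\theta_{\hat k}$, where $\hat k$ minimizes $|Y^--\hat\theta_k|^2+k$. Each $\hat\theta_k$ is a combination of at most $3k$ elements of $A$. The split into a linear part and a constrained part follows [9].

Let $k$ be the smallest of $1,2,4,\dots$ that exceeds $2^{15}\mathcal R^*$. Then $k\le C\mathcal R^*$. If $k>k_{\max}$, the last candidate is the projection of $Y^+$ onto $\operatorname{span}A$. Its risk is at most $N\le k_{\max}$, and we go directly to Step 5 with that candidate. Otherwise put $\epsilon=\sqrt k$.

**Step 1: local entropy of $K$.** Suppose $K\cap\epsilon\mathbb B$ contains at least $e^{4k}$ points at mutual distances greater than $\epsilon/64$. Each corresponding law of $Y$ has Kullback–Leibler divergence at most $k$ from $\mathcal N(0,I/2)$. Fano's inequality gives a testing error of at least $1-(k+\log2)/(4k)\ge1/2$. Thus $\mathcal R^*\ge\frac12(\epsilon/128)^2=2^{-15}k$, a contradiction.

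For $t\ge\epsilon$ we have $(\epsilon/t)(K\cap t\mathbb B)\subset K\cap\epsilon\mathbb B$. Consequently,
$$K\cap t\mathbb B\text{ is covered by }e^{4k}\text{ balls of radius }t/64,\qquad t\ge\epsilon.\tag{13}$$
Since $64>e^4$, the set $K$ contains no centered $k$-dimensional ball of radius $\epsilon$. Lemma 5 gives
$$R:=\max_{a\in A}|Pa|\le4\sqrt k\,\epsilon=4k.$$

**Step 2: local entropy of $PK$.** Fix $t\ge\epsilon$ and let $S=\{x\in K:|Px|\le t\}$. The set $QS$ is symmetric and convex, and has dimension at most $2k$. By the volume bound, it is covered by at most $33^{2k}$ sets $Qx_i+\frac1{16}QS$ with $x_i\in S$.

For each $x\in S$ we can thus choose $i$ and $x'\in S$ such that $v=x-x_i-x'/16$ satisfies $Qv=0$. Then $v\in3(K\cap t\mathbb B)$ and $Px=Px_i+v+Px'/16$. By (13), the set $PS=PK\cap t\mathbb B$ is covered by $e^{Ck}$ balls of radius $3t/64+t/16\le t/8$.

Any subset of $PK$ with diameter at most $2t$ lies in a translate of $2(PK\cap t\mathbb B)$. It can therefore be split into $e^{Ck}$ pieces of diameter at most $t/2$.

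**Step 3: global entropy of $PK$.** Put $b=\log(3m)$. The set $PK$ is a union of at most $e^{2k}$ pieces of diameter at most $8\epsilon\sqrt b$. If $k<b$, this follows from the bound on $R$. If $k\ge b$, it follows from Maurey's argument with $\lceil k/b\rceil$ samples.

After $O(\Lambda)$ applications of Step 2, $PK$ is a union of $2^\kappa$ pieces of diameter at most $2\epsilon$, for an integer $3\le\kappa\le Ck\Lambda$. Therefore $\#A'\le\min(m,2^\kappa)$, and $K'=\operatorname{aco}A'$ satisfies $\varepsilon_\kappa(K')\le2\epsilon$.

Since $\kappa\ge\log(2\#A')$, Theorem 4(a) gives
$$w(K'\cap\Lambda\epsilon\mathbb B)\le C\sqrt\kappa\,\Lambda\epsilon.$$
By Lemma 7 applied to $K'$, there is $\lambda\le Ck\Lambda^{3/2}$ such that $E\Delta_\lambda^2\le Ck\Lambda$.

**Step 4: risk of the candidate.** By maximality of $A'$, there is $u\in K'$ with $|u-P\theta|\le2\epsilon$. Lemma 8(ii) and (6) give
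$$\begin{aligned}|u_k-P\theta|^2&\le4k+4R^2/k+2\langle\xi^+,u_k-u\rangle\\&\le68k+4\lambda+2\Delta_\lambda\big(|u_k-P\theta|+2\sqrt k\big).\end{aligned}$$
Hence $|u_k-P\theta|^2\le C(k+\lambda+\Delta_\lambda^2)$. Since $E|Q\xi^+|^2\le2k$, we obtain
$$E|\hat\theta_k-\theta|^2\le Ck\Lambda^{3/2}.$$

**Step 5: selection.** Condition on $Y^+$, and write $e_j=|\hat\theta_j-\theta|$. We have $\langle\xi^-,\hat\theta_j-\hat\theta_k\rangle=Z_j|\hat\theta_j-\hat\theta_k|$, where each $Z_j$ is standard normal or zero. The definition of $\hat k$ gives
$$e_{\hat k}^2+\hat k\le e_k^2+k+2|Z_{\hat k}|(e_{\hat k}+e_k).$$
It follows that
$$\tfrac12(e_{\hat k}^2+\hat k)\le\tfrac32e_k^2+k+\sum_{j=1,2,4,\dots}(4Z_j^2-j/2)_+.$$
The $j$th summand is at most $32Z_j^4/j$, so the sum has expectation at most $192$. Thus $E(e_{\hat k}^2+\hat k)\le C\Lambda^{3/2}\mathcal R^*$. Since $\hat s\le3\hat k$, the theorem follows. ∎

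## 6. Lower bounds

### 6.1 A forest dictionary

The construction and its covering argument adapt Lifshits's treatment of a critical summation operator on a binary tree [20].

Take $s$ disjoint binary trees with $H$ levels. A node of level $i\in\{1,\dots,H\}$ is a pair $(t,u)$, with $1\le t\le s$ and $u\in\{\pm1\}^{i-1}$. Attach orthonormal vectors $\phi_{t,u}$ to the nodes. For $v\in\{\pm1\}^H$, put
$$g_{t,v}=\sum_{i=1}^H\frac{v_i}i\,\phi_{t,(v_1,\dots,v_{i-1})}.$$
There are $m=s2^H$ such vectors. Each is supported on a path and has length between $1$ and $\sqrt2$. Let $K$ be their absolutely convex hull.

**Lemma 10.** There is an absolute integer $C_2$ such that $\varepsilon_{C_2s}(K)\le\sqrt{3/s}$ for all $s$ and $H$.

*Proof.* Let $h=\sum c_gg$ with $\sum|c_g|\le1$. For a node $\alpha$, let $i(\alpha)$ be its level, and let $\mu(\alpha)$ be the total mass $\sum|c_g|$ of the paths through it. The coordinate $h_\alpha$ satisfies $|h_\alpha|\le\mu(\alpha)/i(\alpha)$. The masses of pairwise incomparable nodes sum to at most 1.

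Call $\alpha$ *heavy* if $\mu(\alpha)\ge i(\alpha)/s$. Every ancestor of a heavy node is heavy. Let $W$ be the set of heavy nodes with no heavy child. Then
$$\sum_{\beta\in W}i(\beta)\le s\sum_{\beta\in W}\mu(\beta)\le s.\tag{14}$$
So there are at most $s$ heavy nodes. The heavy set is described by one bit per root and two bits per heavy node. It therefore has at most $2^{3s+1}$ possible values.

The other nodes form disjoint full subtrees. A subtree with root $\alpha$ contributes at most
$$\mu(\alpha)^2\sum_{i\ge i(\alpha)}i^{-2}\le\frac{2\mu(\alpha)^2}{i(\alpha)}\le\frac{2\mu(\alpha)}s$$
to $|h|^2$. Discarding these coordinates costs squared error at most $2/s$. Round each heavy coordinate toward zero to $q_\alpha/s$, with $q_\alpha\in\mathbb Z$. This adds squared error at most $1/s$.

It remains to count the vectors $q$. Assign each path that meets the heavy set to an element of $W$ at or below its last heavy node. Let $\nu_\beta$ be the mass assigned to $\beta$. For a heavy node $\alpha$, the mass $\mu(\alpha)$ is at most the sum of $\nu_\beta$ over the $\beta\in W$ at or below $\alpha$. By subadditivity of the square root, Cauchy–Schwarz and (14),
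$$\sum_{\alpha\text{ heavy}}\sqrt{|q_\alpha|}\le\sum_{\beta\in W}\sum_{i\le i(\beta)}\sqrt{s\nu_\beta/i}\le2\sum_{\beta\in W}\sqrt{s\,\nu_\beta\,i(\beta)}\le2s.$$
For a given heavy set, the number of such integer vectors is at most
$$e^{2s}\Big(\sum_{q\in\mathbb Z}e^{-\sqrt{|q|}}\Big)^s\le e^{Cs}.$$
This proves the lemma. ∎

**Lower bound in Theorem 4(b).** Take $H=s$, and let $\xi$ be a standard Gaussian vector indexed by the nodes. In tree $t$, follow the path $v^t$ whose next sign is always the sign of $\xi$ at the current node. Put $h=s^{-1}\sum_tg_{t,v^t}\in K$.

The trees are orthogonal, so $|h|\le\sqrt{2/s}$. Each newly visited coordinate of $\xi$ is standard normal given the earlier ones. Hence
$$E\langle\xi,h\rangle=\sqrt{2/\pi}\sum_{i\le s}\frac1i\ge c\log s.$$
The body $\tilde K=\sqrt{s/3}\,K$ has at most $2s2^s$ vertices and is covered by $2^{C_2s}$ unit balls. It satisfies $w(\tilde K\cap\mathbb B)\ge c\sqrt s\log s$. Take $s=\lfloor k/C\rfloor$ with $C$ large enough. ∎

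### 6.2 Proof of Theorem 2

Take $s=\lceil\sqrt n\rceil$, $H=\lfloor\frac14\log_2n\rfloor$ and $k=C_2s$. Let $\rho_X$ be uniform on the $J\le2n^{3/4}$ nodes, and put $\phi_\alpha=\sqrt J\,\mathbf 1_{\{\alpha\}}$. The dictionary is $\{g_{t,v}\}$.

For large $n$, Chernoff's inequality and a union bound show that, with probability at least $1-1/n$, every node has empirical frequency in $[1/(2J),2/J]$. On this event, empirical and population norms differ by a factor of at most $\sqrt2$, and $\omega_g\ge1/\sqrt2$. Therefore $\varepsilon_k(K_{\mathbf x})\le2\varepsilon_k(K)\le C/\sqrt k$.

Put $a^2=(\log2)/(2n)$ and
$$f_{t,v}=a\sum_{i\le H}v_i\,\phi_{t,(v_1,\dots,v_{i-1})}.$$
Choose $v^1,\dots,v^s$ independently and uniformly. Let $y\in\{\pm1\}$ have regression function $f=\sum_tf_{t,v^t}$. This is possible because $|f|\le a\sqrt J\le1$.

Take $h=s^{-1}\sum_tg_{t,v^t}$. Then $\|h\|_{\mathcal L_1}\le\sqrt2$, $\|h\|^2\le2/s$ and $\langle f,h\rangle\ge a\log H$. Let $\bar f$ be the posterior mean of $f$. Every estimator has Bayes risk at least $E\|f\|^2-E\|\bar f\|^2$. Averaging over the prior, we get
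$$E\big(\|\hat f-f\|^2-\|h-f\|^2\big)\ge2a\log H-\frac2s-E\|\bar f\|^2.\tag{15}$$

We bound the last term by a second-moment argument of the kind used for hidden paths in [21]. Fix $t$ and condition on the paths in the other trees. Let $E_0$ denote expectation under the law of the data with the signal in tree $t$ removed. Relative to this law, path $v$ has likelihood ratio
$$\Gamma_v=\prod_{j\le n}\big(1+y_jf_{t,v}(x_j)\big).$$
Write $|v\wedge v'|$ for the length of the common prefix of $v$ and $v'$. Since $\langle f_{t,v},f_{t,v'}\rangle\le a^2|v\wedge v'|$,
$$E_0\Gamma_v\Gamma_{v'}=\big(1+\langle f_{t,v},f_{t,v'}\rangle\big)^n\le2^{|v\wedge v'|/2}.$$
For a prefix $u\in\{\pm1\}^i$, let $\Gamma_u$ be the average of $\Gamma_v$ over its extensions. Then
$$E_0\Gamma_u^2\le\sum_{r\ge0}2^{-r}2^{(i+r)/2}\le4\cdot2^{i/2}.$$
Any randomized rule therefore guesses the first $i$ signs of $v^t$ correctly with probability at most
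$$2^{-i}E_0\max_u\Gamma_u\le2^{-i}\Big(\sum_uE_0\Gamma_u^2\Big)^{1/2}\le2\cdot2^{-i/4}.$$

Apply this to a draw $\tilde v^t$ from the posterior of $v^t$, taken independently of $v^t$ given the data. We obtain
$$E\|\bar f\|^2=\sum_tE\langle f_{t,v^t},f_{t,\tilde v^t}\rangle\le a^2s\sum_{i\ge1}2\cdot2^{-i/4}\le11a^2s.$$
The right side of (15) is thus at least $2a\log H-C/\sqrt n$. For large $n$, this is at least $c(\log\log n)/\sqrt n$. Some fixed choice of paths attains at least the prior average. ∎
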